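\documentclass[10pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bA}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lm}{\mathrm L}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\CHW}{\widetilde{\CH}{}}
\newcommand{\KMW}{\mathbf K^{\mathrm{MW}}}
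\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Res}{\operatorname{Res}}

\theoremstyle{plain}
\newtheorem{problem}{Problem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Efficient generation of projective modules in the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a projective module of rank $r$ over a smooth algebra of dimension $d\geq 2$ over a field. For every $n>r+d/2$, we show that a single class in motivic stable cohomotopy decides whether $M$ can be generated by $n$ elements. Modules on real spheres show that this fails for $n=r+d/2$. Over an algebraically closed field of characteristic zero, and for $d\geq 7$, we deduce criteria for generation by $r+d-3$ elements in Chow--Witt theory and in algebraic cobordism. We also show that the classical Segre classes do not decide generation by $r+d-3$ elements, over any field and in any dimension $d\geq 4$.
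\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative Noetherian ring of dimension $d$, let $M$ be a projective $R$-module of rank $r$, and let $\nu(M)$ be the least size of a generating set of $M$. The theorem of Forster and Swan \cite{Fo,Sw} places $\nu(M)$ between $r$ and $r+d$, and leaves the following question.

\begin{problem}\label{prob}
Given $j<d$, find a cohomological invariant of $M$ that vanishes exactly when $\nu(M)\leq r+j$.
\end{problem}

Suppose that $X=\spec R$ is smooth over a field $k$. If $\nu(M)\leq r+j$, then the Segre classes $s_i(M)\in \CH^i(X)$ vanish for $i>j$. Murthy proved the converse for $j=d-1$ and $k$ algebraically closed \cite{Mu}. Asok, Opie, Shin and Syed \cite{AOSS} treated Problem~\ref{prob} as a lifting problem along $\Gr_r(r+j)\to \BGL_r$ in motivic homotopy theory. They solved it for $j=d-1$ over any perfect field, using a Segre class or a Chow--Witt Euler class according to the parity of $d$. They also showed that the Segre classes solve it for $j=d-2$ when $k$ is algebraically closed of characteristic zero.

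We solve Problem~\ref{prob} for all $j>d/2$ and in every characteristic. Let $\PP(M)=\operatorname{Proj}\operatorname{Sym}M$. Any $n$ generators of $M$ give a nowhere vanishing section of $\OO(1)^{\oplus n}$ on $\PP(M)$. We define the \emph{cohomotopy Segre class} to be the Euler class of this bundle in motivic stable cohomotopy:
\[
\sigma_n(M)=e(\OO(1))^n\in \big[\one,\,S^{\OO(1)^{\oplus n}}\big]_{\SH(\PP(M))}.
\]
This class has a counterpart in commutative algebra. Let $J(M)$ be the affine $R$-scheme of rank one idempotent endomorphisms of $M$, and let $\cL_M$ be the image of the universal idempotent. It is an invertible module on $J(M)$.

\begin{thmx}[cf.\ Theorem~\ref{thm:main}]\label{A}
Let $X=\spec R$ be a smooth affine scheme of $\A^1$-cohomological dimension at most $d\geq 2$ over a perfect field. Let $M$ be a projective $R$-module of rank $r\geq 1$, and let $n>r+d/2$. Then
\[
\nu(M)\leq n\iff \sigma_n(M)=0\iff \nu(\cL_M)\leq n.
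\]
The same holds if $R$ is any regular Noetherian ring of Krull dimension at most $d$ that contains a field.
\end{thmx}

Thus, as soon as $\nu(M)\geq r+\lfloor d/2\rfloor+2$, the number $\nu(M)$ equals both $\nu(\cL_M)$ and the nilpotence order of $e(\OO(1))$. It also follows that generation by $n>r+d/2$ elements descends along field extensions of coprime degrees (Corollary~\ref{cor:springer}). The inequality in Theorem~\ref{A} has to be strict.

\begin{thmx}[cf.\ Theorem~\ref{thm:sphere}]\label{B}
Let $d$ be a positive multiple of $4$, let $r\geq d$, and put $n=r+d/2$. The real algebraic $d$-sphere carries a projective module $M$ of rank $r$ with $\sigma_n(M)=0$ and $\nu(M)=n+1$.
\end{thmx}

Because $\sigma_n(M)$ is a stable class, it can be computed with the slice filtration. Theorem~\ref{thm:explicit} lists, for each $j>d/2$, finitely many motivic cohomology groups whose vanishing makes the classical Segre classes sufficient. In the first case beyond \cite{AOSS}, it gives a criterion with no cohomological hypothesis on $X$.

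\begin{thmx}[cf.\ Theorem~\ref{thm:explicit}]\label{C}
Let $X=\spec R$ be a smooth affine variety of dimension $d\geq 7$ over an algebraically closed field of characteristic zero. Let $M$ be projective of rank $r\geq 1$, and put $n=r+d-3$.
\begin{itemize}
\item We have $\nu(M)\leq n$ if and only if $e(\OO(1))^n=0$ in $\CHW^n(\PP(M),\OO(n))$.
\item If $d$ is even and $r\geq 2$, then $\nu(M)\leq n$ if and only if $s_{d-2}(M)$, $s_{d-1}(M)$ and $s_d(M)$ vanish in algebraic cobordism.
\end{itemize}
\end{thmx}

Neither theory can be replaced by Chow groups. In fact $j=d-1$ and $j=d-2$ are the only values $1\leq j<d$ for which the classical Segre classes can solve Problem~\ref{prob}.

\begin{thmx}[cf.\ Theorem~\ref{thm:segre-fails}]\label{D}
Let $k$ be any field, $r\geq 1$ and $1\leq j\leq d-3$. There is a smooth affine rational $k$-variety of dimension $d$ with a projective module $M$ of rank $r$ such that $s_i(M)=0$ in the Chow ring for all $i>j$, but $\nu(M)>r+j$.
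\end{thmx}

\begin{remark}
Theorem~\ref{B} concerns a bound valid for all fields and all $d$. We do not determine the best range over a fixed field such as $\C$. Our explicit criteria are proved in characteristic zero only.
\end{remark}

\subsection{Related literature}
The closest earlier work is \cite{AOSS}, whose formulation of the problem we use. Liu and Yang \cite{LY} obtain criteria for generation by $r+d-3$ elements under additional cohomological hypotheses, which hold for instance on total spaces of vector bundles of rank at least two.

The idea of testing for bundle monomorphisms by a cohomotopy Euler class on a projective bundle comes from topology. It goes back to Haefliger and Hirsch \cite{HH} and was developed by Crabb \cite{Cr} and Koschorke \cite{Ko}; see \cite[\S4]{LMPZ} for a recent account of the complex case.

To carry it out motivically we need a $\PP^1$-suspension theorem for spheres. In characteristic zero this is a special case of a theorem of Asok, Bachmann and Hopkins \cite{ABH}. We include a proof of the required estimate over any perfect field. That proof is inspired by Bachmann's description of $\Gm$-loop spaces by affine Grassmannians \cite{Ba19}, by its use for spheres in positive characteristic by Bachmann and Hopkins \cite{BHop}, and by the work of Segal \cite{Se} and Mitchell \cite{Mi} in topology.

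The hypersurfaces in the proof of Theorem~\ref{D} adapt a construction of Mohan Kumar \cite{MK}. Building on the same work, Mandal \cite{Ma} found modules with trivial Chern classes that are not stably free, in dimension $p+2$ for $p$ prime. For the link between degrees of points and Euler characteristics, compare \cite{ELW}.

\subsection{Paper outline}
Section~\ref{sec:stiefel} compares a Stiefel variety with a space of nullhomotopies of the Euler class. Section~\ref{sec:obstruction} applies obstruction theory to this comparison and proves Theorems~\ref{A} and~\ref{C}. Section~\ref{sec:sharp} constructs the examples of Theorems~\ref{B} and~\ref{D}.

\subsection{Preliminaries and conventions}\label{ss:conv}
The field $k$ is perfect, except in \S\ref{ss:segre}. A \emph{sheaf} is a Nisnevich sheaf of spaces on smooth $k$-schemes, and a \emph{motivic space} is an $\A^1$-invariant sheaf. We always write $n=r+j$.
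\begin{enumerate}
\item A sheaf or spectrum is \emph{$c$-connective} if its stalks are $(c-1)$-connected. A map is $c$-connective if its fibers on stalks are $(c-1)$-connected. Such maps are closed under composition and base change.

\item\label{it:L} Motivic localization $\Lm$ preserves finite products and $c$-connective objects \cite[Chapter 6]{Mo}. If $\cB'\to\cB$ is a map of motivic spaces and $F$ is a sheaf over $\cB$, then $\Lm(F\times_\cB\cB')\simeq \Lm F\times_\cB\cB'$ \cite[Proposition 3.15]{Ho17}. We omit $\Lm$ in front of spheres and cofibers.

\item\label{it:morel} For $m\geq 3$, the sphere $\A^m\setminus 0\simeq S^{2m-1,m}$ is $(m-1)$-connective with $\pi_{m-1}=\KMW_m$. On connected motivic spaces, $\Omega^{1,1}$ contracts homotopy sheaves, and $(\KMW_{m+1})_{-1}=\KMW_m$ \cite[Chapter 6]{Mo}.

\item\label{it:AHW} We write $\BGL_r$ for the stack of rank $r$ vector bundles, $\Gr_r(n)$ for the Grassmannian of rank $r$ quotients of $\OO^n$, and $\St_r(n)$ for the variety of linearly independent $r$-tuples in $\A^n$. Let $U$ be smooth and affine. The simplicial set $\pi_0\BGL_r(U\times\Delta^\bullet)$ is constant by Lindel's theorem, and $|\BGL_r(U\times\Delta^\bullet)|\simeq(\Lm\BGL_r)(U)$. Moreover, $\Omega\Lm\BGL_r\simeq\Lm\GL_r$, and a bundle on $U$ has $n$ generators if and only if its classifying map lifts to $\Lm\Gr_r(n)$ \cite{AHW1,AHW2}. The space $\Lm\St_r(n)$ is $j$-connective, and the fiber of $\Lm\St_r(n)\to\Lm\St_{r-1}(n)$ is $\A^{j+1}\setminus 0$ \cite[\S2]{AOSS}.

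\item We say that $X$ has \emph{$\A^1$-cohomological dimension at most $d$} if $H^i(X,\bA(\cL))=0$ for all $i>d$, all strictly $\A^1$-invariant sheaves $\bA$ with $\Gm$-action, and all line bundles $\cL$. This holds if $\dim X\leq d$. We include the twists because they occur in Moore--Postnikov obstruction theory, for which we refer to \cite[\S6.1]{AF}.

\item\label{it:euler} For a vector bundle $V$ on $U$, put $S^V=\Sigma^\infty V/(V\setminus 0)\in \SH(U)$. Every section $s$ of $V$ defines a map $\one\to S^V$. Since $V\to U$ is an $\A^1$-equivalence, these maps are canonically homotopic, and they define the Euler class $e(V)$. The section $s$ also gives a canonical nullhomotopy of $e(V)$ on the open set where $s\neq 0$. These constructions commute with pullback.

\item\label{it:segre} In an oriented theory such as $\CH^*$ or algebraic cobordism $\MGL^{2*,*}$, the total Segre class is $c(M)^{-1}$. The cohomology of $\PP(M)$ is obtained from that of $X$ by adjoining $h=c_1(\OO(1))$ with the single relation $\sum_i(-1)^ic_i(M)h^{r-i}=0$. Hence $h^n=0$ if and only if $s_i(M)=0$ for all $i>j$.
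\end{enumerate}

\section{A stable model for Stiefel varieties}\label{sec:stiefel}

The goal of this section is Theorem~\ref{thm:comparison}. We record two general lemmas in \S\ref{ss:fib}, treat spheres in \S\ref{ss:susp}, and pass to Stiefel varieties in \S\ref{ss:comp}.

\subsection{Fiber sequences and purity}\label{ss:fib}

The first lemma is well known.

\begin{lemma}\label{lem:fib}
Let $E\to\BGL_r$ be a map of sheaves with fiber $F$. Then $\Lm F$ is the fiber of $\Lm E\to\Lm\BGL_r$. If $F$ is a motivic space, then $E\simeq\BGL_r\times_{\Lm\BGL_r}\Lm E$.
\end{lemma}

\begin{proof}
The sheaf $E$ is the homotopy quotient of $F$ by $\GL_r$. Since $\Lm$ preserves products, $E$ is motivically equivalent to the homotopy quotient $\widetilde E$ of $\Lm F$ by $\Lm\GL_r$. The latter lies over $\mathrm B(\Lm\GL_r)\simeq\Lm\BGL_r$, with fiber $\Lm F$. The sheaf of lifts to $\widetilde E$ of any map $U\to\Lm\BGL_r$ is Nisnevich locally on $U$ equivalent to $\Lm F$, so it is $\A^1$-invariant. Hence $\widetilde E$ is a motivic space, and $\widetilde E\simeq\Lm E$. The last assertion can be checked on fibers over the connected sheaf $\BGL_r$.
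\end{proof}

Fix a pointed connected motivic space $\cB$. For a sheaf $F$ over $\cB$, put
\[
F'=\Lm(F\times_\cB *)\simeq\operatorname{fib}(\Lm F\to\cB).
\]
The functor $F\mapsto F'$ preserves colimits and inverts motivic equivalences, by \S\ref{ss:conv}\eqref{it:L}.

\begin{lemma}\label{lem:purity}
Let $Y$ be a smooth scheme with a map to $\cB$, and let $Z\subset Y$ be closed of codimension at least $c$. Then $Y'/(Y\setminus Z)'$ is $c$-connective. If $Z$ is smooth of codimension $c$, and its normal bundle becomes trivial on a vector bundle torsor over $Z$, then $Y'/(Y\setminus Z)'\simeq S^{2c,c}\wedge Z'_+$.
\end{lemma}

\begin{proof}
Suppose first that $Z$ is smooth, with normal bundle $N$. Deformation to the normal cone gives maps of pairs of $Y$-schemes
\[
(Y,Y\setminus Z)\longrightarrow(D,D\setminus (Z\times\A^1))\longleftarrow(N,N\setminus Z).
\]
We claim that they induce equivalences on quotients after applying $(-)'$. The diagram commutes with \'etale base change, so the claim is Nisnevich local on $Y$. We may therefore assume that $Y\to\cB$ is null. Then $(-)'$ is the product with $\Omega\cB$, and the claim is the purity theorem \cite[\S3, Theorem 2.23]{MV} smashed with $(\Omega\cB)_+$.

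Thus $Y'/(Y\setminus Z)'$ is the Thom space of the pullback of $N$ to $Z\times_\cB *$, which proves both assertions for smooth $Z$. For general $Z$, use a stratification by smooth subschemes.
\end{proof}

\subsection{A connectivity estimate for spheres}\label{ss:susp}

Let $\Bun_m(U)$ be the groupoid of rank $m$ bundles on $\PP^1_U$ trivialized along $\infty$, and let $\Bun_m^e$ be the part of degree $-e$. Let $\Quot_m^e$ be the scheme of subsheaves $\Lambda\subset\OO_{\PP^1}^m$ whose quotient has length $e$ and is supported in $\A^1=\spec k[t]$. It is smooth of dimension $me$, and forgetting the embedding maps it to $\Bun_m^e$.

\begin{lemma}\label{lem:bun}
Let $m\geq 2$ and $e\geq 1$.
\begin{enumerate}
\item The natural map $\Lm\Bun_m\to\Omega^{2,1}\Lm\BGL_m$ is an equivalence. The connected components of this space are the $\Lm\Bun_m^a$ for $a\in\Z$.
\item For any map $\Bun_m^e\to\cB$, the cofiber of $(\Quot_m^e)'\to(\Bun_m^e)'$ is $e$-connective.
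\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $U$ be smooth and affine. Then $\Bun_m(U)$ is the fiber of the restriction to $\infty$,
\[
\BGL_m(\A^1_U)\times_{\BGL_m(\Gm\times U)}\BGL_m(\A^1_U)\longrightarrow\BGL_m(U).
\]
Replace $U$ by $U\times\Delta^\bullet$. Geometric realization preserves a pullback of simplicial spaces when the base and one of the two factors have constant simplicial sets of components \cite[\S4.2]{AHW1}. By \S\ref{ss:conv}\eqref{it:AHW}, this applies to both pullbacks here, and identifies $|\Bun_m(U\times\Delta^\bullet)|$ with $(\Omega^{2,1}\Lm\BGL_m)(U)$. The sheaf of components is $(\Gm)_{-1}=\Z$, and it is detected by the degree.

(2) Let $B_i\subset\Bun_m^e$ be the open substack of bundles that are fiberwise $\bigoplus\OO(a_l)$ with all $a_l\leq i$. A bundle $E$ lies in $B_0$ exactly when $H^1(E^\vee(-1))=0$ on fibers. A lift of $E$ to $\Quot_m^e$ is a map $E\to\OO^m$ extending the trivialization at $\infty$. So $\Quot_m^e\to B_0$ is a torsor under a vector bundle. Twisting by $\OO(i[0])$ likewise makes $\Quot_m^{e+mi}$ a vector bundle torsor over $B_i$.

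The locus of a splitting type with $a_1\geq 1$ has codimension
\[
h^1(\operatorname{End}E)\geq\sum_{l\geq 2}(a_1-a_l-1)=(m-1)(a_1-1)+a_1+e>e.
\]
By Lemma~\ref{lem:purity}, applied to $\Quot_m^{e+mi}$, the cofiber of $B_0'\to B_i'$ is $e$-connective. Now pass to the colimit over $i$.
\end{proof}

\begin{proposition}\label{prop:susp}
For $m\geq 3$, the unit maps
\[
u\colon S^{2m-1,m}\to\Omega^{2,1}S^{2m+1,m+1}\qquad\text{and}\qquad S^{2m-1,m}\to\Omega^\infty\Sigma^\infty S^{2m-1,m}
\]
are $(2m-3)$-connective. Here $\Sigma^\infty$ denotes $\PP^1$-stabilization.
\end{proposition}

\begin{proof}
The functor $\Omega^{2i,i}$ lowers connectivity by at most $i$, so the second assertion follows from the first by iteration.

Put $G=\Omega^{2,1}S^{2m+1,m+1}$. By \S\ref{ss:conv}\eqref{it:morel}, the space $G$ is $(m-1)$-connective and $u$ is an isomorphism on $\pi_{m-1}$. It suffices to find a map of motivic $S^1$-spectra
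\[
g\colon S^{2m,m}\longrightarrow\Sigma G
\]
with $(2m-1)$-connective cofiber. Indeed, any such $g$ equals $\Sigma u\circ a$ for some $a\in\operatorname{End}(\KMW_m)=\GW(k)$, and $a$ is invertible because $g$ is an isomorphism on $\pi_m$. The cofiber of $u$ is then $S^1$-stably $(2m-2)$-connective. Both spaces are simply connected, so the relative Hurewicz theorem gives the result.

\emph{Step 1: the base.} Fix $e>2m$, and take $\cB=\Lm\Bun^e_{m+1}$ with any base point. Consider the maps
\[
\Bun_m^e\xrightarrow{\ \oplus\,\OO\ }\Bun_{m+1}^e,\qquad\Bun_m^{e-1}\xrightarrow{\ \oplus\,\OO(-[0])\ }\Bun_{m+1}^e.
\]
Since $\PP^1$ is a suspension, direct sum induces a loop map on $\Omega^{2,1}$. By Lemma~\ref{lem:bun}(1), both maps therefore localize to translates of the map $\Omega^{2,1}\Lm\BGL_m\to\Omega^{2,1}\Lm\BGL_{m+1}$ on identity components. The fiber of that map is $G$. So $(\Bun_m^e)'\simeq G\simeq(\Bun_m^{e-1})'$, while $(\Bun^e_{m+1})'\simeq *$.

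\emph{Step 2: a stratification.} Put $Y=\Quot_{m+1}^e$. Let $\lambda\colon\Lambda\to\OO$ be the last coordinate, and let $Y_a\subset Y$ be the locus where $\operatorname{coker}\lambda$ has length $a$.

The open stratum $Y_0$ consists of the quotients generated by the first $m$ basis vectors. The image of the last basis vector is arbitrary, so $Y_0$ is a vector bundle over $\Quot_m^e$, with zero section $\Lambda_0\mapsto\Lambda_0\oplus\OO$. Dividing the last coordinate by a monic polynomial of degree $a$ shows that $Y_a$ has dimension $a+(m+1)(e-a)$. Its codimension is thus $ma$.

Over the open set $Y_0\cup Y_1$, the zero scheme of $\lambda$ is finite with fibers of length at most one. It therefore embeds as a closed subscheme with support $Y_1$. It parametrizes pairs $(x,\Lambda)$ such that $x\in\A^1$ and $\lambda$ maps onto $\OO(-x)$. Division by $t-x$ shows that this scheme, which we identify with $Y_1$, is a vector bundle over $\Quot_m^{e-1}$ with zero section $\Lambda_0\mapsto\Lambda_0\oplus\OO(-[0])$.

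The normal bundle of $Y_1$ in $\A^1\times Y$ is $\Lambda_x^\vee$. Its normal bundle in $Y$ is the quotient of this by $\partial\lambda/\partial t$, namely $(\ker\lambda)_x^\vee$. Now $\ker\lambda$ is a bundle on $\PP^1\times Y_1$ that is trivial along $\infty$. Pull it back to an affine vector bundle torsor over $Y_1$, which exists by Jouanolou's trick. Lindel's theorem on the two affine charts of $\PP^1$ then gives $(\ker\lambda)_x\cong(\ker\lambda)_1\cong(\ker\lambda)_\infty$. So the normal bundle becomes trivial.

\emph{Step 3: the map $g$.} By Step 1 and Lemma~\ref{lem:bun}(2), there are maps $Y'\to *$, $Y_0'\to G$ and $Y_1'\to G$ with $2m$-connective cofibers. Combining the first two with Lemma~\ref{lem:purity}, we get maps
\[
S^{2m,m}\wedge (Y_1')_+\simeq(Y_0\cup Y_1)'/Y_0'\longrightarrow Y'/Y_0'\longrightarrow\Sigma G
\]
with $2m$-connective cofibers. Pass to $S^1$-spectra. Because $G$ is $(m-1)$-connective, the projection $S^{2m,m}\wedge (Y_1')_+\to S^{2m,m}$ has $(2m-1)$-connective fiber. It therefore has a section, and the cofiber of the section is $(2m-1)$-connective. Let $g$ be this section followed by the displayed maps.
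\end{proof}

\subsection{The comparison map}\label{ss:comp}

Fix $n$. Let $\cN_r(U)$ be the space of nullhomotopies of $e(\OO(1)^{\oplus n})$ in $\SH(\PP^{r-1}\times U)$. This defines a motivic space $\cN_r$. A frame $(v_1,\dots,v_r)$ gives the nowhere vanishing section $\sum x_iv_i$ of $\OO(1)^{\oplus n}$. By \S\ref{ss:conv}\eqref{it:euler}, we obtain a map
\[
\theta_r\colon\Lm\St_r(n)\longrightarrow\cN_r.
\]

\begin{theorem}\label{thm:comparison}
If $j=n-r\geq 2$, then $\theta_r$ is $(2j-1)$-connective. In particular, $\cN_r$ is $j$-connective.
\end{theorem}

\begin{proof}
We use induction on $r$. For $r=0$, both spaces are points. Forgetting $v_r$ and restricting to the hyperplane $x_r=0$ give a commutative square
\[
\begin{array}{ccc}
\Lm\St_r(n)&\xrightarrow{\ \theta_r\ }&\cN_r\\
\downarrow&&\downarrow\\
\Lm\St_{r-1}(n)&\xrightarrow{\theta_{r-1}}&\cN_{r-1}.
\end{array}
\]
The bottom map is $(2j+1)$-connective and its source is connected. So it suffices to show that the map on vertical fibers over the standard frame $(e_1,\dots,e_{r-1})$ is $(2j-1)$-connective.

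Write $\A^n=A\oplus C$, where $A$ is spanned by this frame and $\dim C=j+1$. The left fiber is $C\setminus 0$. Let $p=[0:\dots:0:1]$. By homotopy invariance, $\cN_{r-1}(U)$ is also the space of nullhomotopies of the Euler class on $(\PP^{r-1}\setminus p)\times U$. For every $c\in C(U)$, the section
\[
s_c=x_1e_1+\dots+x_{r-1}e_{r-1}+x_rc
\]
has no zeros on this open set. Its restriction to $x_r=0$ is independent of $c$. So $c\mapsto s_c$ defines a map $C\to\cN_{r-1}$, which is constant at the base point. The right fiber is thus $\Lm(C\times_{\cN_{r-1}}\cN_r)$.

A $U$-point of $C\times_{\cN_{r-1}}\cN_r$ consists of $c\in C(U)$ and an extension across $p\times U$ of the nullhomotopy given by $s_c$. By Zariski excision, we may compute such extensions in the chart $x_r=1$. This chart is $A$, the bundle $\OO(1)$ is trivialized there by $x_r$, and $s_c(a)=(a,c)$. An extension is therefore the same as a stable nullhomotopy of the map
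\[
\frac{A}{A\setminus 0}\wedge U_+\xrightarrow{\ \mathrm{id}\wedge c\ }\frac{A}{A\setminus 0}\wedge\frac{C}{C\setminus 0}.
\]
The first factor is invertible in $\SH(k)$. It follows that
\[
C\times_{\cN_{r-1}}\cN_r\simeq\operatorname{fib}\big(C\to\Omega^\infty\Sigma^\infty C/(C\setminus 0)\big),
\]
and $C\setminus 0$ maps to this fiber by its tautological nullhomotopy. Since $C$ is contractible, the map on fibers is the unit
\[
C\setminus 0\to\Omega\,\Omega^\infty\Sigma^\infty\Sigma(C\setminus 0)=\Omega^\infty\Sigma^\infty(C\setminus 0).
\]
It is $(2j-1)$-connective by Proposition~\ref{prop:susp} with $m=j+1$.
\end{proof}

\section{The cohomotopy Segre class and efficient generation}\label{sec:obstruction}

We first show that $\sigma_n$ is a complete obstruction, and then compare it with more familiar classes.

\subsection{The complete obstruction}\label{ss:complete}

Let $\cE(U)$ be the space of pairs consisting of a rank $r$ bundle $M$ on $U$ and a nullhomotopy of $e(\OO(1)^{\oplus n})$ in $\SH(\PP(M))$. This is a sheaf over $\BGL_r$ with fiber $\cN_r$. By Lemma~\ref{lem:fib},
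\begin{equation}\label{eq:lift}
\sigma_n(M)=0\iff M\colon X\to\Lm\BGL_r\text{ lifts to }\Lm\cE.
\end{equation}

\begin{theorem}\label{thm:main}
Let $d\geq 2$. Suppose that $X=\spec R$ is smooth over $k$ of $\A^1$-cohomological dimension at most $d$, or that $R$ is a regular Noetherian ring of dimension at most $d$ containing a field. Let $M$ be projective of rank $r\geq 1$, and let $j>d/2$. The following are equivalent:
\[
\text{\rm(i)}\ \ \nu(M)\leq n;\qquad\text{\rm(ii)}\ \ \nu(\cL_M)\leq n;\qquad\text{\rm(iii)}\ \ \sigma_n(M)=0.
\]
\end{theorem}

\begin{proof}
The module $\cL_M$ is a quotient of the pullback of $M$, so (i) implies (ii). The map $J(M)\to\PP(M)$ is a vector bundle torsor, and $\OO(1)$ pulls back to $\cL_M$. So (ii) implies (iii) by homotopy invariance.

Assume (iii). A surjection from $\OO^n$ onto a vector bundle gives a nowhere vanishing section of $\OO(1)^{\oplus n}$ on its projectivization. This defines a map $\Gr_r(n)\to\cE$ over $\BGL_r$. Note that $j\geq 2$. By Lemma~\ref{lem:fib} and Theorem~\ref{thm:comparison}, the map
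\begin{equation}\label{eq:universal}
\Lm\Gr_r(n)\longrightarrow\Lm\cE
\end{equation}
has $(2j-1)$-connective fiber $F$, and $\Lm\cE$ is connected with $\pi_1=\Gm$.

Suppose that $X$ is smooth. By \eqref{eq:lift}, the map $M$ lifts to $\Lm\cE$. The obstructions to lifting further along \eqref{eq:universal} lie in the groups $H^{i+1}(X,(\pi_iF)(\det M))$ with $i+1\geq 2j>d$. These groups vanish, so (i) holds.

In the regular case, Popescu's theorem writes $X=\lim X_\alpha$, with $X_\alpha$ smooth and affine over the prime field. By continuity of $\SH$, both $M$ and the vanishing of $\sigma_n(M)$ descend to some $X_\alpha$. Extend sheaves to \'etale $X$-schemes by filtered colimits. The stalks of the extended sheaves are filtered colimits of the original stalks, so \eqref{eq:universal} gives a $d$-connective map of Nisnevich sheaves on $X$. The Nisnevich topos of $X$ has homotopy dimension at most $d$ \cite[\S3]{CM}. Hence global sections lift along this map. A lift is defined over some $X_\beta$, where it yields $n$ generators.
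\end{proof}

\begin{corollary}\label{cor:springer}
In the smooth case of Theorem~\ref{thm:main}, let $k_1,\dots,k_m$ be finite extensions of $k$ whose degrees have greatest common divisor $1$. If every $M\otimes_kk_i$ can be generated by $n$ elements, then so can $M$.
\end{corollary}

\begin{proof}
Let $I\subset\GW(k)$ be the annihilator of $\sigma_n(M)$. By the projection formula, $I$ contains the images of the transfers $\GW(k_i)\to\GW(k)$, which are the trace transfers of bilinear forms \cite{Ho14}. So $I$ contains $[k_i:k]$ times the hyperbolic plane for each $i$, and hence the hyperbolic plane itself. Some $[k_i:k]$ is odd, and by Scharlau's computation the corresponding transfer is surjective on Witt groups. Therefore $1\in I$.
\end{proof}

\subsection{Comparison with classical invariants}

Theorem~\ref{C} is the case $c=0$, $j=d-3$ of the next result. The case $c=1$, $j=d-2$ gives criteria for generation by $r+d-2$ elements over fields such as $\C(t)$, for $d\geq 5$.

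\begin{theorem}\label{thm:explicit}
Let $k$ have characteristic zero and cohomological dimension at most $c<\infty$. Let $X$ be a smooth affine $k$-variety of dimension at most $d\geq 2$, let $M$ be projective of rank $r\geq 1$, and let $j>d/2$.
\begin{enumerate}
\item Suppose that $H^{2w-s,w}(X,\Z/\ell)=0$ whenever $\ell$ is prime, $s\geq 1$ and
\[
j+1+s(\ell-1)\leq w<d+c.
\]
Then $\nu(M)\leq n$ if and only if $s_i(M)=0$ in $\CH^i(X)$ for all $i>j$.
\item Suppose that $j\geq d+c-3$. Then $\nu(M)\leq n$ if and only if $e(\OO(1))^n=0$ in $\CHW^n(\PP(M),\OO(n))$.
\item Suppose that $j\geq d+c-3$, that $j$ is odd, and that $r\geq 2$. Then $\nu(M)\leq n$ if and only if $s_i(M)=0$ in $\MGL^{2i,i}(X)$ for all $i>j$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $P=\PP(M)$, and let $W\in\SH(k)$ be the Thom spectrum of $-\OO(1)^{\oplus n}$ on $P$. Then $\sigma_n(M)\in[W,\one]$. By Theorem~\ref{thm:main} and \S\ref{ss:conv}\eqref{it:segre}, it suffices in each case to show that $[W,\one]$ injects into the cohomology of $W$ in the theory concerned.

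We write $\mathsf f_q$ and $\mathsf s_q$ for effective covers and slices. Under our hypotheses on $k$, we have \cite{Le,RSO}
\[
\lim_q\mathsf f_q\one=0,\qquad\mathsf s_q\one=\bigvee_s\Sigma^{2q-s,q}H(E_2^{s,2q}),
\]
where $E_2$ is the Adams--Novikov $E_2$-term. For $q>0$, the group $E_2^{s,2q}$ is finite, and it has no $\ell$-torsion unless $1\leq s\leq q/(\ell-1)$. By the Thom isomorphism and the projective bundle formula, $[W,\mathsf s_q\one]$ vanishes for a given $q>0$ provided that the groups
\begin{equation}\label{eq:groups}
H^{2w-s,w}(X,\Z/\ell),\qquad w\geq j+1+q,\quad 1\leq s\leq q/(\ell-1),
\end{equation}
all vanish.

Every affine open subset of $X$ has \'etale cohomological dimension at most $d+c$. If $w\geq d+c$, the Beilinson--Lichtenbaum theorem \cite{Vo} therefore identifies \eqref{eq:groups} with \'etale cohomology, in degree $2w-s>w\geq d+c$. So \eqref{eq:groups} vanishes for $w\geq d+c$.

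If $[W,\mathsf s_q\one]=0$ for all $q\geq q_0$, then the tower $[W,\mathsf f_q\one]$, $q\geq q_0$, has surjective transition maps and zero limit. In that case $[W,\mathsf f_{q_0}\one]=0$.

(1) All the groups \eqref{eq:groups} vanish. So $[W,\one]$ injects into $[W,\mathsf s_0\one]=\CH^n(P)$.

(2) The groups \eqref{eq:groups} vanish for $q\geq 2$. So $[W,\one]$ injects into $[W,E]$, where $E=\one/\mathsf f_2\one$. The spectrum $E$ is an extension of $\mathsf s_0\one=H\Z$ by $\mathsf s_1\one=\Sigma^{1,1}H\Z/2$. Hence $\pi_{2i,i}E$ vanishes on fields for $i\geq 1$.

Let $\underline\pi_iE$ be the $i$-th homotopy module of $E$. By the Rost--Schmid resolution, $[W,\Sigma^i\underline\pi_iE]$ is a subquotient of the sum of the groups $\pi_{2i,i}E(k(x))$ over the points $x\in P$ of codimension $n+i$. It thus vanishes for $i\geq 1$, and $[W,E]$ injects into $[W,\tau_{\leq 0}E]$. The map $\one\to\tau_{\leq 0}E$ factors through $\tau_{\leq 0}\one=\KMW_*$. Therefore $[W,\one]$ injects into $[W,\KMW_*]=\CHW^n(P,\OO(n))$.

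(3) We show that $[W,E]\to[W,\MGL/\mathsf f_2\MGL]$ is injective. The unit of $\MGL$ is the identity on $\mathsf s_0$. On $\mathsf s_1$ it is the Bockstein $\beta\colon\Sigma^{1,1}H\Z/2\to\Sigma^{2,1}H\Z$. The first slice differential of $\one$ is $\mathrm{Sq}^2$ after reduction modulo $2$ \cite[\S\S2, 4]{RSO}. Under the Thom isomorphism it becomes
\[
\delta\colon H^{2n-1,n}(P,\Z)\to H^{2n+1,n+1}(P,\Z/2),\qquad\delta(y)=\mathrm{Sq}^2\bar y+nh\bar y.
\]
Since $H^{2w-1,w}(X,\Z/2)=0$ for $w\geq j+3$, the target is $H^{2j+3,j+2}(X,\Z/2)\,h^{r-1}$. For $a\in H^{2j+3,j+2}(X,\Z)$, the same vanishing gives $\mathrm{Sq}^2\bar a=0$. As $j$ is odd, we get
\[
\delta(ah^{r-2})=(r-2+n)\,\bar ah^{r-1}=\bar ah^{r-1}.
\]
Thus the image of $\delta$ contains the reduction of every integral class, that is, it contains $\ker\beta$.

Now let $x\in[W,E]$ map to zero in $[W,\MGL/\mathsf f_2\MGL]$. Its image in $\CH^n(P)$ is zero, so it comes from some $z\in H^{2n+1,n+1}(P,\Z/2)$. Exactness for $\MGL/\mathsf f_2\MGL$ gives $\beta z=\beta\delta(y)$ for some $y$. Then $z-\delta(y)\in\ker\beta$, so $z$ lies in the image of $\delta$. Hence $x=0$.
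\end{proof}

\section{Sharpness of the bounds}\label{sec:sharp}

We now show that $\sigma_n$ is not a complete obstruction at $j=d/2$, and that the classical Segre classes are not complete for $1\leq j\leq d-3$.

\subsection{Modules on real spheres}

\begin{theorem}\label{thm:sphere}
Let $j\geq 2$ be even, let $r\geq 2j$, and let $X=\spec\R[x_0,\dots,x_{2j}]/(\sum x_i^2-1)$. There is a projective module $M$ of rank $r$ on $X$ with $\sigma_n(M)=0$ and $\nu(M)=n+1$.
\end{theorem}

\begin{proof}
We construct a family of modules with a nonzero Pontryagin class, and then choose a member for which $\sigma_n$ vanishes.

\emph{Step 1: a Weil restriction.} The quadric $X_\C$ contains a closed subvariety $Z\cong\A^j$ with $\A^1$-contractible complement $U$, and $X_\C\simeq X_\C/U\simeq S^{2j,j}$ \cite{ADF}. Let $\Res$ denote Weil restriction from $\C$ to $\R$. Put $Y=\Res X_\C$ and $Y^\circ=Y\setminus\Res Z$.

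Weil restriction preserves motivic equivalences \cite[\S3]{BHoy}, so $\Res U$ is contractible. Its complement in $Y^\circ$ is the complex variety $Z\times\overline U$, which is contractible over $\C$ and has codimension $j$. Purity gives
\[
Y^\circ\simeq(\spec\C)_+\wedge S^{2j,j},\qquad Y/Y^\circ\simeq S^{4j,2j}.
\]
So for every strictly $\A^1$-invariant sheaf $\bA$, the group $H^i(Y,\bA)$ vanishes unless $i\in\{0,j,2j\}$, and every class in $H^{2j}(Y,\bA)$ comes from $Y/Y^\circ$. In particular $\operatorname{Pic}Y=0$.

For $b\geq 1$, let $f_b$ be $2b$ times the identity of the pointed sphere $X_\C$. This class is represented by a morphism of varieties \cite[\S4.2]{AHW2}. The space $Y/Y^\circ$ is the norm of the pointed space $X_\C/U$ \cite[\S3]{BHoy}. Hence $\Res f_b$ is compatible with a self-map $\rho_b\in\GW(\R)$ of $Y/Y^\circ$. Over $\C$ this self-map is $f_b\wedge\overline{f_b}$, and on real points it is $f_b(\C)$. So $\rho_b$ has rank $4b^2$ and signature $2b$. In particular, it is divisible by $b$ in $\GW(\R)$.

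\emph{Step 2: the modules.} A generator of $\widetilde K_0(X_\C)=\Z$ is represented by a bundle $B$ of rank $j$, because $X_\C\simeq S^{2j,j}$ has no cohomology above degree $j$. Its class $c_j(B)\in H^{2j}(X(\C),\Z)$ is nonzero. Pull $B$ back along the counit $Y_\C\to X_\C$, push it forward to $Y$, and add a free summand of rank $r-2j$. Call the resulting bundle $V$. Let $\iota\colon X\to Y$ be the unit of the adjunction, and put
\[
M_b=\iota^*(\Res f_b)^*V.
\]
The inclusion of $X(\R)=S^{2j}$ in $X(\C)$ is a homotopy equivalence. On $X(\R)$, the bundle $M_b$ is stably the real bundle underlying $f_b^*B$. As $j$ is even, $p_{j/2}(M_b)=\pm 4b\,c_j(B)\neq 0$. On the other hand, a real bundle of rank $j$ on $S^{2j}$ satisfies $p_{j/2}=e^2=0$. So $M_b$ has no complement of rank $j$, and $\nu(M_b)>n$.

\emph{Step 3: the last obstruction is torsion.} Try to lift $V$ along $\Lm\cE\to\Lm\BGL_r$. The fiber $\cN_r$ is $j$-connective. By Step 1, the first obstruction that can be nonzero is a class
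\[
o\in H^{2j}(Y,\bA),\qquad\bA=\pi_{2j-1}\cN_r.
\]
We have $\cN_r\simeq\Omega\,\Omega^{\infty}T$, where $T$ is the dual of the Thom spectrum of $-\OO(1)^{\oplus n}$ on $\PP^{r-1}$. Thus $\bA=\pi_{2j}T$.

We claim that $H^{2j}(X,\bA)$ is torsion. Decompose $T_\Q=T^+\vee T^-$ according to the action of $\langle-1\rangle$. The transfer embeds $H^{2j}(X,\pi_{2j}T^+)$ in $H^{2j}(X_\C,\pi_{2j}T^+)$, which is zero. By \cite{Ba18}, the sheaf $\pi_{2j}T^-$ is the constant real \'etale sheaf on $\pi_{2j}$ of the real realization of $T_\Q$. That group is $H^{r-j}(\R\PP^{r-1})$ with possibly twisted rational coefficients. It vanishes because $0<r-j<r-1$. This proves the claim.

Choose $b\geq 1$ with $b\,\iota^*o=0$. Since $o$ comes from $Y/Y^\circ$, we have
\[
\iota^*(\Res f_b)^*o=\rho_b\cdot\iota^*o=0.
\]
There are no later obstructions on $X$, which has dimension $2j$. So $M_b$ lifts to $\Lm\cE$, and $\sigma_n(M_b)=0$ by \eqref{eq:lift}. Then $\sigma_{n+1}(M_b)=0$ as well, and Theorem~\ref{thm:main} gives $\nu(M_b)\leq n+1$.
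\end{proof}

\subsection{Modules with vanishing Segre classes}\label{ss:segre}

\begin{proposition}\label{prop:line}
Let $j\geq 1$ and $m=2\cdot(j+1)!$. Let $K$ be a field with a simple extension $E$ of degree $m$. There is a nonempty affine open subset $X_K$ of $Y=\PP^2_K\times(\PP^1_K)^j$ on which $\cL=\OO(2,1,\dots,1)$ satisfies
\[
c_1(\cL)^{j+1}=0\ \text{ in }\CH^{j+1}(X_K),\qquad([\cL]-1)^{j+1}\neq 0\ \text{ in }K_0(X_K).
\]
\end{proposition}

\begin{proof}
Let $\gamma\in\CH_1(Y)$ be the sum of the classes of a line in each of the $j+1$ factors. Expanding the power gives
\[
c_1(\cL)^{j+1}=m\gamma,\qquad c_1(\cL)\cdot\gamma=j+2,\qquad c_1(T_Y)\cdot\gamma=2j+3.
\]
By Riemann--Roch,
\begin{equation}\label{eq:chi}
\chi\big(Y,([\cL]-1)^{j+1}\big)=\frac m2\big((j+1)(j+2)+2j+3\big)\equiv\frac m2\pmod m.
\end{equation}

A line in $\PP^2$ gives a subvariety $(\PP^1)^{j+1}\subset Y$. For each of its $j+1$ projections to $(\PP^1)^j$, take the fiber over a closed point with residue field $E$. Let $Z$ be the union of these curves. The cycle $m\gamma$ is represented on $Z$, and $E$ embeds over $K$ in the residue field of every point of $Z$.

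We enlarge $Z$ to an ample divisor with the same property. Choose sections $f_1,\dots,f_s$ of an ample line bundle whose common zero set is $Z$. Let $\Phi(u,v)$ be the homogenized minimal polynomial of a generator of $E$. Define
\[
F_1=f_1,\qquad F_{i+1}=\Phi\big(F_i,f_{i+1}^{\,m^{i-1}}\big),\qquad D=\{F_s=0\}.
\]
Then $D\supset Z$. Suppose that $y\in D$ and that $E$ does not embed in $K(y)$. Then $\Phi$ has only the trivial zero over $K(y)$. By descending induction, all the $f_i$ vanish at $y$. So $y\in Z$, a contradiction. Thus $E$ embeds in the residue field of every point of $D$. In particular $D\neq Y$.

Put $X_K=Y\setminus D$. It is affine, and $c_1(\cL)^{j+1}$ vanishes on it because $Z\subset D$.

The group $G_0(D)$ is generated by the pushforwards of the sheaves $\OO_{\widetilde V}$, where $\widetilde V$ runs over the normalizations of the integral closed subschemes of $D$. Each $\widetilde V$ is an $E$-scheme, so its Euler characteristic over $K$ is divisible by $m$. By the localization sequence, $\chi$ modulo $m$ descends to $K_0(X_K)$. Now \eqref{eq:chi} shows that $([\cL]-1)^{j+1}$ is nonzero there.
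\end{proof}

\begin{theorem}\label{thm:segre-fails}
Let $k$ be any field, $r\geq 1$ and $1\leq j\leq d-3$. There are a smooth affine rational $k$-variety $X$ of dimension $d$ and a line bundle $\cL$ on $X$ such that $M=\cL\oplus\OO^{r-1}$ has $s_i(M)=0$ in $\CH^i(X)$ for all $i>j$, and $\nu(M)>r+j$.
\end{theorem}

\begin{proof}
Taking products with affine spaces, we may assume that $d=j+3$. Apply Proposition~\ref{prop:line} to $K=k(t)$ and $E=K(t^{1/m})$. Spread $X_K$ out over an open subset of $\A^1_k$. If this subset is small enough, we obtain an affine open subset $X\subset\PP^2\times(\PP^1)^j\times\A^1$ on which $c_1(\cL)^{j+1}=0$. Hence $s_i(M)=(-c_1(\cL))^i=0$ for $i>j$.

Suppose that $M\oplus Q\cong\OO^{r+j}$. Then $Q$ has rank $j$ and $[Q]=j+1-[\cL]$. So in $K_0(X)$ we have
\[
0=\lambda^{j+1}[Q]=\sum_i\binom{j+1}{i}(-[\cL])^i=(1-[\cL])^{j+1}.
\]
This is false after restriction to $X_K$.
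\end{proof}

\begin{remark}
Proposition~\ref{prop:line} applies directly to finite fields and to number fields, where it gives examples of dimension $j+2$. Over these fields, the classical Segre classes already fail to decide generation by $r+d-2$ elements, for every $d\geq 3$.
\end{remark}

\end{document}
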